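# The noise spectrum of last-passage percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the rate at which last-passage percolation forgets its environment. Resample each weight with probability $1-e^{-t}$, where $0\le t\le1$. In the plane, with geometric or exponential weights, we prove that the travel times across a square of side $n$ before and after resampling have correlation $(1+tn^{1/3})^{-1}$, and that the geodesics share on average $n(1+tn^{1/3})^{-2}$ vertices. The estimates are two-sided, uniform in $t$, and accurate up to a factor $\exp((\log\log n)^C)$. They also determine the lower tail of the Fourier spectrum of the travel time. The proof uses only curvature of the limit shape and one-point fluctuation estimates. Under these hypotheses it expresses the noise exponents in terms of the fluctuation exponent in every dimension.

## 1 Introduction

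At a fixed time, a random growth model is described by the exponent $\chi$ for the fluctuations of travel times and the exponent $\xi$ for the wandering of geodesics. For the exactly solvable planar models in the Kardar–Parisi–Zhang (KPZ) class, $\chi=1/3$ and $\xi=2/3$. This paper asks whether these numbers also determine how the model responds to a perturbation of its environment.

For critical planar percolation, the corresponding question was answered in three steps. Benjamini, Kalai and Schramm [BKS99] proved that crossings are noise sensitive. Schramm and Steif [SS10] showed that a polynomially small noise suffices. Garban, Pete and Schramm [GPS10] then found the whole lower tail of the Fourier spectrum, and with it the size of the correlation at every noise level, in terms of static exponents.

For last-passage percolation, the first step was taken by Ahlberg, Hillairet and Toropova [AHT26]. They proved that travel times with geometric weights decorrelate when a proportion $t\gg1/\log n$ of the bits in a Bernoulli encoding of the weights is resampled. For resampling of the weights themselves they conjectured a transition at $t\asymp n^{-1/3}$. This is the scale at which geodesics lose their macroscopic overlap [GH24, ADS24, Bha26b]. Here we obtain the analogue of the third step, at the level of exponents, for both travel times and geodesics.

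### 1.1 Main result

Let $d\ge1$ and let $\omega=(\omega_z)_{z\in\mathbb Z^{d+1}}$ be i.i.d. weights. A **directed path** increases one coordinate by one at each step. Its weight is the sum of $\omega_z$ over its vertices, the first one excluded. For $u\le v$, the **travel time** $T(u,v)$ is the largest weight of a directed path from $u$ to $v$, and a maximising path is a **geodesic**. Put $\mathbf e_+=(1,\dots,1)$ and $T_n=T(0,n\mathbf e_+)$, and let $\pi_n$ be the union of the geodesics from $0$ to $n\mathbf e_+$.

The configuration $\omega^t$ is obtained from $\omega$ by resampling each weight independently with probability $1-e^{-t}$. We call this the **site-resampling noise**.

We write $a\lesssim b$ if
$$a\le \exp\big((\log\log n)^C\big)\,b\qquad\text{for all large }n,$$
uniformly in all other parameters, where $C$ depends only on $d$ and the law of the weights. We write $a\approx b$ if $a\lesssim b$ and $b\lesssim a$. In particular, $a\approx b$ implies $a=n^{o(1)}b$.

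**Theorem 1.1.** *Consider planar last-passage percolation with geometric or exponential weights. Uniformly in $t\in[0,1]$,*
$$\operatorname{Corr}\big(T_n(\omega),T_n(\omega^t)\big)\approx\frac1{1+tn^{1/3}},\qquad \mathbb E\big|\pi_n(\omega)\cap\pi_n(\omega^t)\big|\approx\frac n{(1+tn^{1/3})^2}.$$

For fixed $t>0$ the correlation is therefore $n^{-1/3+o(1)}$. It tends to zero as soon as $tn^{1/3}\ge\exp((\log\log n)^C)$ for a suitable $C$. This confirms the conjecture of [AHT26] up to that factor, but we do not treat the case where $tn^{1/3}$ diverges more slowly. For the overlap, the variance argument of [Cha14, ADS24] gives the upper bound $Cn/(tn^{1/3})$. The theorem shows that the true exponent is $2$ rather than $1$.

### 1.2 Noise sensitivity and the spectrum

A square-integrable function of finitely many weights has an orthogonal Efron–Stein decomposition $f=\sum_Sf^{[S]}$. Here $f^{[S]}$ depends only on the weights in $S$ and has mean zero in each of them. The **spectral sample** $\mathscr S_n$ is the random non-empty set with
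$$\mathbb P(\mathscr S_n=S)=\|T_n^{[S]}\|_2^2/\operatorname{Var}(T_n).$$

**Theorem 1.2.** *In the setting of Theorem 1.1, uniformly in integers $k\ge1$,*
$$\mathbb P(|\mathscr S_n|\le k)\approx\min\{1,\,kn^{-1/3}\}.$$

### 1.3 Scaling relations in every dimension

Both theorems are cases of a result that requires neither planarity nor exact solvability. For $x\in\mathbb R^{d+1}$, let $\langle x\rangle=x_1+\dots+x_{d+1}$ be the **level** of $x$, and let $\|x\|_\perp$ be its Euclidean distance to the line $\mathbb R\mathbf e_+$. Let $\psi(x)=\lim_{n\to\infty}n^{-1}\mathbb E\,T(0,\lfloor nx\rfloor)$ be the shape function.

We assume that there are $\chi\in(0,1/2)$ and $\alpha,c,C>0$ such that the following hold, with $\mathcal C=\{x:\|x\|_\perp\le\alpha\langle x\rangle\}$.

- **(A0)** The weights are bounded below, unbounded above, and have an exponential moment. Moreover, $\operatorname{Var}(\omega_0\mid\omega_0\ge a)\ge c$ for every $a$.
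- **(A1)** The function $\psi$ is $C^2$ near $\mathbf e_+$, and its Hessian there is negative definite on $\mathbf e_+^\perp$.
- **(A2)** For $v\in\mathcal C\cap\mathbb Z^{d+1}$ and $y\ge0$, we have $\mathbb P\big(|T(0,v)-\psi(v)|>y\langle v\rangle^\chi\big)\le Ce^{-cy}$.
- **(A3)** For all large $n$, we have $\mathbb P\big(T_n>\psi(n\mathbf e_+)+cn^\chi\big)\ge c$.

A condition like (A0) is used in [ADS24]. Curvature and fluctuation hypotheses like (A1)–(A3) are customary in work on scaling relations [Cha13, Ale23]. Define
$$\xi=\frac{1+\chi}2,\qquad \zeta=\frac{\min\{1,d\xi\}}{1-2\chi}.$$

**Theorem 1.3.** *Let $d\ge1$ and assume (A0)–(A3). Uniformly in $t\in[0,1]$ and $k\ge1$,*
$$\begin{aligned}
\operatorname{Corr}\big(T_n(\omega),T_n(\omega^t)\big)&\approx(1+tn^{1-2\chi})^{1-\zeta},\\
\mathbb E\big|\pi_n(\omega)\cap\pi_n(\omega^t)\big|&\approx n\,(1+tn^{1-2\chi})^{-\zeta},\\
\mathbb P(|\mathscr S_n|\le k)&\approx\min\{1,kn^{2\chi-1}\}^{\zeta-1}.
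\end{aligned}$$

We have $\zeta>1$ whenever $d\ge2$, and also when $d=1$ and $\chi>1/5$. In these cases noise sensitivity and chaos share the threshold $t\approx\operatorname{Var}(T_n)/n$. For $d\ge2$ the theorem gives $\operatorname{Cov}(T_n(\omega),T_n(\omega^t))\approx t^{-2\chi/(1-2\chi)}$ beyond the threshold.

The hypotheses are known for the models of Theorem 1.1; see Section 7.2. For other models Theorem 1.3 is conditional.

### 1.4 The overlap length

A segment of length $\ell$ has fluctuations of order $\ell^\chi$, and the noise changes its travel time by about $\sqrt{t\ell}$. These quantities agree at the **overlap length**
$$m_t=\min\{n,\,t^{-1/(1-2\chi)}\}.$$
We show that the two geodesics behave as one below this length and as independent paths above it. This picture comes from the physics of directed polymers. In particular, da Silveira and Bouchaud [dSB04] predicted a power-law decay of correlations and attributed it to accidental intersections of the paths.

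The main difficulty is to prove independence above $m_t$. Our argument has three parts.

1. **Decorrelation improves itself.** Once correlations of travel times are small at some scale, they decay as a power at larger scales. The reason is that the two geodesics can meet only if an arm event occurs in both configurations in many independent annuli.
2. **The improvement can be started for a coarser noise.** If blocks of length $m_t$ are resampled with probability close to one, correlations are trivially small. Alternating the first part with log-convexity in the noise strength lets us make that probability small.
3. **Site-resampling is at least as strong as this weak block noise.** The comparison rests on showing that two geodesics in the same block share a vertex with probability $\gtrsim1$. This also gives the lower bounds.

Annulus decompositions of this kind are central in [GPS10, TV23]. Ganguly and Hammond [GH24] used stability of travel times and near-optimal paths to locate a perturbed geodesic. Bhatia [Bha26a, Bha26b] developed this further for Brownian last-passage percolation.

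For the directed landscape, the information carried by a strip or a box is studied in [HP24, GGH26, Him26]. Himwich [Him26] shows that a strip of duration $\varepsilon$ explains a variance of order $\varepsilon^{4/3}$. Summing over $1/\varepsilon$ strips, with $\varepsilon=m_t/n$, gives the order of the correlation in Theorem 1.1. Other borrowed ideas are credited where they are used.

### 1.5 Organization of the article

Section 2 collects regularity estimates, and Section 3 relates covariances to meeting probabilities of geodesics. Section 4 defines and estimates the arm events. Sections 5 and 6 treat the scales below and above the overlap length. The theorems are proved in Section 7, and Section 8 lists open problems.

## 2 Regularity of travel times and geodesics

From now on we assume (A0)–(A3). This section fixes notation and constructs one event on which all travel times and geodesics are well behaved.

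### 2.1 Some notation

Subtracting a constant from the weights changes neither geodesics nor covariances, so we assume that $\psi(\mathbf e_+)=0$. By symmetry and (A1), after decreasing $\alpha$, the function $\psi$ is strongly concave on $\mathcal C\cap\{\langle x\rangle=1\}$ and
$$-C\|x\|_\perp^2/\langle x\rangle\le\psi(x)\le-c\|x\|_\perp^2/\langle x\rangle\qquad(x\in\mathcal C).\tag{2.1}$$

Superadditivity gives $\mathbb ET_n\le0$. Together with (A2) and (A3), this shows that $\operatorname{Var}(T_n)\asymp n^{2\chi}$ and that the negative part of $T_n$ has mean at least $cn^\chi$. The Paley–Zygmund inequality then gives $\mathbb P(T_n<-c'n^\chi)\ge c'$.

If $a\le b$ and $h=\langle b-a\rangle$, the $d+1$ cyclic permutations of $b-a$ sum to $h\mathbf e_+$. By superadditivity and a union bound, there is therefore $\epsilon>0$ such that, for all large $h$,
$$\mathbb P\big(T(a,b)<-\epsilon h^\chi\big)\ge\epsilon.\tag{2.2}$$

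Let $\gamma_{u,v}$ be the geodesic from $u$ to $v$ whose sequence of steps is lexicographically smallest, and let $\gamma_{u,v}(k)$ be its vertex at level $k$. Subpaths of these **selected** geodesics are again selected geodesics. Hence the intersection of two of them is empty or a single subpath.

Put $L=(\log n)^3$ and $r_*=\lceil L^5\rceil$. A **scale** is an integer in $[r_*,(d+1)n]$. A quantity is **negligible** if it is $O(n^{-A})$ for every $A$. An event holds **with overwhelming probability** (w.o.p.) if its complement has negligible probability.

A pair $u\le v$ has **length** $\ell=\langle v-u\rangle$. It is **$\lambda$-straight** if $\|v-u\|_\perp\le\lambda L\ell^\xi$. We say **straight** when $\lambda$ is some constant independent of $n$, and constants in $O(\cdot)$ may depend on $\lambda$. Since $\xi<3/4$, a straight pair of length at least $r_*$ has slope $\|v-u\|_\perp/\ell=o(1)$. When a pair $(u,v)$ and a level $k$ are given, we write
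$$k^*=\min\{k-\langle u\rangle,\langle v\rangle-k\}.$$

For each integer $r\ge1$, tile $\mathbf e_+^\perp$ by cubes of diameter $r^\xi$.

- An **$r$-cell** consists of the vertices of one level that project into one cube.
- The **$r$-net** contains one vertex $z_W$ from each non-empty $r$-cell $W$.
- An **$r$-block** consists of the vertices that project into one cube and have level in an interval $(ir,(i+1)r]$.

Non-empty $1$-cells and $1$-blocks are single vertices.

### 2.2 The regular event

Each argument below takes place in a ball of radius $n^2$. We call $\omega$ **regular** if
$$|T(u,v)-\psi(v-u)|\le\langle v-u\rangle^\chi\log^2n$$
for all $u,v$ in the concentric ball of radius $n^3$ with $v-u\in\mathcal C$. By (A2), this holds w.o.p., wherever the ball is centred. The following consequences come from a standard chaining argument; compare [BSS14].

**Lemma 2.1.** *Let $\omega$ be regular and let $(u,v)$ be a straight pair of length $\ell$.*

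(i) *We have $|T(u,v)|=O(L^2\ell^\chi)$.*

(ii) *If $\ell\ge r_*$ and $a\le b$ lie on a geodesic from $u$ to $v$, then*
$$\Big\|(b-a)-\frac{\langle b-a\rangle}{\ell}(v-u)\Big\|\le L\langle b-a\rangle^\xi.$$
*In particular, $(a,b)$ is straight, and at level $k$ the geodesic is within $L(k^*)^\xi$ of the segment $[u,v]$.*

(iii) *Let $r_*\le r\le\ell/4$. If $u',v'$ differ from $u,v$ by at most $r$ in level and by $O(Lr^\xi)$ in $\|\cdot\|_\perp$, then $T(u',v')=T(u,v)+O(L^2r^\chi)$.*

Distances to a segment are always measured within a level.

*Proof.* Take any $a\le b$, of length $r$. For a large enough constant $j$, the point $w=b+jr\mathbf e_+$ satisfies $w-a\in\mathcal C$. Since $T(a,b)\le T(a,w)-T(b,w)$, we obtain
$$T(a,b)\le-c\|b-a\|_\perp^2/r+Cr^\chi\log^2n.\tag{2.3}$$
This gives the upper bound in (i). If $v-u\in\mathcal C$, the lower bound follows from (2.1). Otherwise straightness forces $\ell^{1-\chi}=O(L^2)$, and the lower bound follows because the weights are bounded below.

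For (ii), consider a geodesic of slope $o(1)$ and length $r$, where $r^{1-\xi}\ge\log^2n$. Its weight is at least $-o(r)$, so by (2.3) both of its halves have slope $o(1)$. Let $\delta$ be the distance from its middle vertex to its chord. Strong concavity and regularity give $c\delta^2/r\le3r^\chi\log^2n$, and hence $\delta=O(r^\xi\log n)$.

Now bisect the geodesic from $u$ to $v$ repeatedly, for as long as the pieces satisfy $r^{1-\xi}\ge\log^2n$. The changes of slope sum to $O(1/\log n)$, so the preceding estimate applies at every step. The step at length $r$ changes the piecewise linear interpolation by a function with supremum $O(r^\xi\log n)$ and Lipschitz constant $O(r^{\xi-1}\log n)$. The total change of an increment over $h$ levels is therefore at most
$$C\log n\sum_{r}\min\{r^\xi,hr^{\xi-1}\}=O(h^\xi\log n).$$
If the final pieces have length of order $r$, the remaining error is $O(\min\{h,r\})=O(h^\xi\log^2n)$. This proves (ii).

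For (iii), note that both pairs are straight. Take the vertices $a,b$ at levels $\langle u\rangle+2r$ and $\langle v\rangle-2r$ on a geodesic for either pair. By (ii), the pairs $(u,a)$, $(u',a)$, $(b,v)$ and $(b,v')$ are straight, with lengths in $[r,3r]$. By (i), rerouting to the other pair of endpoints costs $O(L^2r^\chi)$. ∎

## 3 Noise, covariance and overlap

We work with a family of noises. In the **$(m,s)$-noise**, $\omega'$ is obtained from $\omega$ by resampling each $m$-block independently with probability $1-e^{-s}$. Site-resampling is the case $m=1$.

### 3.1 Properties of the noise

Let $|S|_m$ be the number of $m$-blocks that meet $S$. Then
$$\mathbb E[f(\omega)g(\omega')]=\sum_Se^{-s|S|_m}\,\mathbb E\big[f^{[S]}g^{[S]}\big].\tag{3.1}$$
Thus $\operatorname{Cov}(f(\omega),g(\omega'))$ is a symmetric positive semidefinite form. For $f=g$ it is non-increasing and log-convex in $s$. Also, $\omega$ and $\omega'$ can be realised as conditionally independent $(m,s/2)$-perturbations of a third configuration.

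Fix a pair $(u,v)$, and let $\gamma,\gamma'$ be its selected geodesics in $\omega,\omega'$. The main quantity in the proof is
$$N_k(r)=\mathbb P\big(\gamma(k)\text{ and }\gamma'(k)\text{ lie in the same }r\text{-cell}\big).$$
Let $p_W$ be the conditional probability of $\gamma(k)\in W$ given the third configuration. Then $N_k(r)=\mathbb E\sum_Wp_W^2$. The inequality $2p_Wp_{W'}\le p_W^2+p_{W'}^2$ yields
$$\mathbb P\big(\|\gamma(k)-\gamma'(k)\|\le x\big)\le C(1+x/r^\xi)^dN_k(r).\tag{3.2}$$
In particular $N_k(r)\ge n^{-C}$, so negligible errors can be absorbed into $N_k(r)$.

The next lemma is a form of Newman's covariance inequality [New80].

**Lemma 3.1.** *Let $X_1,\dots,X_M$ be travel times with $\operatorname{Cov}(X_i(\omega),X_i(\omega'))\le\sigma^2$ for every $i$. If $f$ is a function of $(X_1,\dots,X_M)$ that is $b$-Lipschitz in each coordinate, then*
$$\operatorname{Cov}(f(\omega),f(\omega'))\le b^2M^2\sigma^2.$$

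*Proof.* Put $G=b\sum_iX_i$. Both $G+f$ and $G-f$ are increasing in the weights. Harris' inequality, applied conditionally on the resampled set, gives
$$\operatorname{Cov}\big((G+f)(\omega),(G-f)(\omega')\big)\ge0.$$
The cross terms cancel by symmetry, so $\operatorname{Cov}(f(\omega),f(\omega'))\le\operatorname{Cov}(G(\omega),G(\omega'))$. Cauchy–Schwarz for the semidefinite form completes the proof. ∎

### 3.2 Covariance and overlap

For site-resampling, write $\mathsf C(t)$ for the covariance of $T=T(u,v)$ in $\omega$ and $\omega^t$. Write $\mathsf O(t)=\mathbb E|\pi(\omega)\cap\pi(\omega^t)|$, where $\pi$ is the union of the geodesics from $u$ to $v$. Both functions are non-increasing by (3.1). The following relation goes back to [Cha14, ADS24].

**Lemma 3.2.** *We have $-\mathsf C'(t)\ge ce^{-t}\mathsf O(t)$. Consequently,*
$$t\,\mathsf O(2t)\le C\,\mathsf C(t)\quad(0\le t\le1),\qquad \sum_{|S|=1}\|T^{[S]}\|_2^2\ge c\lim_{t\to\infty}\mathsf O(t).\tag{3.3}$$

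*Proof.* For a set $B$ of vertices, let $\mathbb E_B$ denote averaging over the weights in $B$, and put $\nabla_B=\mathrm{Id}-\mathbb E_B$. By (3.1),
$$-\mathsf C'(t)=\sum_z\mathbb E[\nabla_zT(\omega)\nabla_zT(\omega^t)].$$
Let $u\le z\le v$ with $z\ne u$. Given the other weights, $T$ equals a constant plus $\omega_z\vee\theta$ for some $\theta\in[-\infty,\infty)$, and $z\in\pi$ exactly when $\omega_z\ge\theta$. Let $\theta'$ be the corresponding threshold in $\omega^t$, and put $\bar\theta=\theta\vee\theta'$.

Conditionally on the two thresholds, the term indexed by $z$ equals
$$e^{-t}\operatorname{Cov}(\omega_z\vee\theta,\omega_z\vee\theta')\ge e^{-t}\operatorname{Var}(\omega_z\vee\bar\theta)\ge ce^{-t}\,\mathbb P(\omega_z\ge\bar\theta).$$
The first inequality holds because $x\vee(\theta\wedge\theta')-x\vee\bar\theta$ is increasing in $x$. The second follows from (A0). The last probability is at least the conditional probability that $z\in\pi(\omega)\cap\pi(\omega^t)$.

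Summing over $z$ proves the first claim. Omitting $u$ costs at most a factor two, since $v$ is always counted. For (3.3), integrate over $[t,2t]$, and then let $t\to\infty$ in $-e^t\mathsf C'(t)$. ∎

### 3.3 The influence of blocks

For the $(m,s)$-noise and a scale $r$, define
$$\mathsf I_r=\sum_S|S|_r\,e^{-s|S|_m}\|T^{[S]}\|_2^2\ \ge\ \operatorname{Cov}(T(\omega),T(\omega')).$$
The following estimate is a two-configuration analogue of the box-influence bounds in [GGH26].

**Lemma 3.3.** *For a straight pair of length at least $r$,*
$$\mathsf I_r\lesssim r^{2\chi}\Big(1+\frac1r\sum_kN_k(r)\Big).$$

*Proof.* We have $\mathsf I_r=\sum_B\mathbb E[\nabla_BT(\omega)\nabla_BT(\omega')]$, where $B$ runs over the $r$-blocks.

Consider two regular configurations that agree outside $B$. Their travel times are equal unless one of their selected geodesics meets $B$. In any case they differ by $O(L^2r^\chi)$, by Lemma 2.1(i) and (ii) applied to the part of either geodesic within the levels of $B$. Writing $g_B=\mathbf 1_{\{\gamma\cap B\ne\emptyset\}}$, we obtain
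$$|\nabla_BT|\le CL^2r^\chi(g_B+\mathbb E_Bg_B),$$
up to a term of negligible $L^2$ norm. By (3.1), the contribution of $B$ is thus at most
$$CL^4r^{2\chi}\,\mathbb P(\gamma\text{ and }\gamma'\text{ both meet }B)+\text{negligible}.$$

By Lemma 2.1(ii), w.o.p. each geodesic meets $O(L^d)$ blocks in each slab $(ir,(i+1)r]$. If both meet the same block, they are within $O(Lr^\xi)$ of each other at every level of that slab. By (3.2), the probabilities above, summed over a complete slab, are at most $L^{O(1)}N_k(r)$ for each level $k$ in the slab. We average over $k$ and sum over slabs. The two end slabs contribute $L^{O(1)}r^{2\chi}$ to $\mathsf I_r$. ∎

## 4 Bounds on the probability of nearly being on a geodesic

For $u\le z\le v$, define the **deficit**
$$D(z;u,v)=T(u,v)-T(u,z)-T(z,v)\ge0.$$
We first show that geodesics between two windows have few midpoints. We then show that a small deficit can be turned into a nearby visit at a small cost in probability. Together these facts bound the probability of the arm events.

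### 4.1 Geodesics have few midpoints

Let $z$ have level $k$, and let $R$ be a scale. Let $\mathcal U(z,R)$ be the set of pairs $(u,v)$ at levels $k-R$ and $k+R$ such that $\|u-z\|_\perp$ and $\|v-z\|_\perp$ are at most $3LR^\xi$.

**Proposition 4.1.** *For $x\ge1$,*
$$\mathbb P\big(\|\gamma_{u,v}(k)-z\|\le x\text{ for some }(u,v)\in\mathcal U(z,R)\big)\le L^{O(1)}(x/R^\xi)^d.$$

Alexander [Ale23] proved a result of this kind for first-passage percolation. We borrow his distinction between small overlaps and frequently used vertices. As in [BHS22], we also use the BK inequality: under a product measure, the probability that an increasing event $F$ has $q$ disjoint witnesses is at most $\mathbb P(F)^q$. See [AGH18] for general weight distributions.

*Proof.* Enlarge $\mathcal U(z,R)$ by replacing $3$ with $4$. We show that w.o.p. the geodesics of the enlarged family have at most $L^{O(1)}$ distinct vertices at level $k$.

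This suffices. The probability in the statement does not depend on $z$. Among the at least $cR^{d\xi}$ vertices of level $k$ within $R^\xi$ of $z$, the corresponding event then occurs for at most $L^{O(1)}x^d$.

Put
$$J=\lceil L^5\rceil,\quad h=\lfloor R/J\rfloor,\quad r=\lfloor hL^{-5/\chi}\rfloor,\quad q=\lceil L\rceil,\quad g=\lfloor r/q\rfloor.$$
If $r<r_*$, then $R\le L^{O(1)}$ and there is nothing to prove. Otherwise, cut each geodesic at level $k$ into a lower and an upper half.

*Step 1. There is $M=L^{O(1)}$ such that w.o.p. one cannot find $M$ halves on the same side of level $k$, any two of which share at most $g$ vertices.*

Divide the levels on that side into $J$ intervals with lengths in $[h,2h]$. On the regular event, each half has weight at least $-O(L^2R^\chi)$. So on one of the intervals it has a piece of weight at least
$$-O(L^2J^{\chi-1}h^\chi)=-o(h^\chi).$$
The type of this piece is the pair $(a,b)$ of $r$-net points in the cells of its endpoints. There are $L^{O(1)}$ possible types. For a suitable $M$, any $M$ halves therefore supply $q$ pieces of the same type.

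Remove from each of these pieces the vertices that it shares with the others. The removed vertices form at most $q$ runs, each of at most $r$ vertices. By Lemma 2.1, their total weight is $O(qL^2r^\chi)=o(h^\chi)$.

What remains gives $q$ disjoint witnesses for the following increasing event $F_{a,b}$. There is a directed path from the cell of $a$ to the cell of $b$, all of whose pairs of vertices are $9$-straight, and whose weight is at least $-\epsilon h^\chi/2$ after deleting at most $q$ runs of at most $r$ vertices each.

Suppose that $F_{a,b}$ occurs and $\omega$ is regular. We can fill the deleted runs with geodesics and move the endpoints to $a$ and $b$. By Lemma 2.1 this costs $o(h^\chi)$, so $T(a,b)\ge-\epsilon h^\chi$. Thus $\mathbb P(F_{a,b})\le1-\epsilon/2$ by (2.2). The BK inequality bounds the probability of $q$ disjoint witnesses by $(1-\epsilon/2)^q$, which is negligible. A union bound over types completes Step 1.

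*Step 2. Counting midpoints.*

Choose one geodesic for each distinct vertex at level $k$. If $M$ of them share a vertex below level $k$, their upper halves are pairwise disjoint, because selected geodesics intersect in a single subpath. This is excluded by Step 1.

Each lower half therefore shares more than $g$ vertices with at most $M(R+1)/g$ others. Choosing lower halves greedily and applying Step 1 again, we find that there are at most
$$M\big(1+M(R+1)/g\big)=L^{O(1)}$$
geodesics. ∎

### 4.2 From a small deficit to a nearby visit

Set $C_1=6+5/\chi$. We need the next estimate for two configurations at once. The case $t=0$ gives the estimate for one configuration.

**Proposition 4.2.** *Let $z$ have level $k$ and let $r$ be a scale. Let $\mathcal U$ be a set of pairs $(u,v)$ such that $(u,z)$ and $(z,v)$ are straight and have length at least $L^{C_1}r$. Define*
$$\begin{aligned}
E&=\{D(z;u,v)\le L^4r^\chi\text{ for some }(u,v)\in\mathcal U\},\\
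E^+&=\{\|\gamma_{u,v}(k)-z\|\le L^{C_1+3}r^\xi\text{ for some }(u,v)\in\mathcal U\}.
\end{aligned}$$
*Then, uniformly in $t\ge0$,*
$$\mathbb P(\omega,\omega^t\in E)\lesssim\mathbb P(\omega,\omega^t\in E^+)+\text{negligible}.$$

The idea is to attract the geodesic by inserting a heavy path near $z$. Gaining $L^4r^\chi$ over a length $r$ would be too expensive, so we use a slightly larger length $h$.

*Proof.* Put $h=r\lceil L^{5/\chi}\rceil$, $J=\lceil L^5\rceil$ and $\Lambda=(\log\log n)^2$. Note that $2Jh\le L^{C_1}r$. Let
$$Q=\{w:\ k<\langle w\rangle\le k+Jh,\ \|w-z\|_\perp\le L^2(Jh)^\xi\}.$$
Fix a large constant $\lambda'$. For $1\le j\le J$, a **link** in slab $j$ is a $\lambda'$-straight pair $(a,b)$ of $r$-net points at levels $k+(j-1)h$ and $k+jh$, both within $\lambda'L(Jh)^\xi$ of $z$ in $\|\cdot\|_\perp$. There are $L^{O(1)}$ links. A link is **good** if $\psi(b-a)\ge-3\Lambda h^\chi$.

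*Step 1. Finding a link to improve.*

Let $Y_j$ be the maximum of $(T(a,b)-\psi(b-a))_+/h^\chi$ over the links in slab $j$. These variables are independent, and (A2) gives $\mathbb Ee^{cY_j/2}\le L^{O(1)}$. Hence $\sum_jY_j\le J\Lambda$ w.o.p.

Assume this inequality and regularity, and let $(u,v)$ witness $E$. Let $z_j$ be the vertex of $\gamma_{z,v}$ at level $k+jh$, and let $a_j$ be the $r$-net point in its cell. By Lemma 2.1, each $(a_{j-1},a_j)$ is a link, and
$$\sum_{j=1}^JT(a_{j-1},a_j)\ge-O\big(L^2(Jh)^\chi\big)-O(JL^2r^\chi)\ge-Jh^\chi.$$
Since $\psi\le0$, it follows that
$$\sum_{j=1}^J\Big(Y_j+|\psi(a_j-a_{j-1})|/h^\chi\Big)\le3J\Lambda.$$
So one of these links, say $(a,b)$, is good and has $T(a,b)\le3\Lambda h^\chi$. By the bound on the deficit and Lemma 2.1(iii),
$$T(u,v)\le T(u,a)+T(a,b)+T(b,v)+O(L^4r^\chi)\le T(u,a)+4\Lambda h^\chi+T(b,v).$$

Let $T^Q(u,v)$ be the largest weight of a path from $u$ to $v$ that avoids $Q$. We have shown that, outside a negligible event, $E$ implies for some good link $e=(a,b)$ the event
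$$F_e=\big\{\exists(u,v)\in\mathcal U:\ u\le a,\ b\le v,\ T(u,a)+4\Lambda h^\chi+T(b,v)\ge T^Q(u,v)\big\}.$$

*Step 2. The cost of the improvement.*

Let $H_e$ be the event that some path from $a$ to $b$, lying in $Q$ apart from its first vertex, has weight greater than $4\Lambda h^\chi$. We claim that $\mathbb P(H_e)\gtrsim1$ for every good link.

Put $q=\lceil\Lambda^3\rceil$, $i=\lfloor h/(2(d+1)q)\rfloor$ and $b'=b-qi\,\mathbf e_+$. By (2.1) and (A2), we have $T(a,b')\ge-C\Lambda h^\chi$ with probability at least $1/2$. By (A3), each of the $q$ consecutive diagonal pieces from $b'$ to $b$ has travel time at least $ci^\chi$ with probability at least $c$. These events are independent, and
$$qi^\chi\ge c\Lambda^{3/2}h^\chi.$$
Thus $T(a,b)>4\Lambda h^\chi$ with probability at least $c^q/2\gtrsim1$. The geodesic stays in $Q$ w.o.p. by Lemma 2.1(ii), which proves the claim.

*Step 3. Improving both configurations.*

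Condition on the resampled set and on the weights of both configurations outside $Q$. The events $F_e$ and $H_e$, in either configuration, are increasing in the remaining independent weights. The conditional probability of $H_e$ is $\mathbb P(H_e)$. For good links $e,e'$, Harris' inequality therefore gives
$$\mathbb P(\omega\in F_e,\ \omega^t\in F_{e'})\lesssim\mathbb P(\omega\in F_e\cap H_e,\ \omega^t\in F_{e'}\cap H_{e'}).$$
On $F_e\cap H_e$, some pair in $\mathcal U$ has $T(u,v)>T^Q(u,v)$, so its geodesic meets $Q$. On the regular event this implies $E^+$, by Lemma 2.1(ii). Summing over the $L^{O(1)}$ pairs of good links completes the proof. ∎

### 4.3 Arm events

We now approximate the deficit by a quantity that does not depend on the levels near $z$. Suppose that $(u,z)$ and $(z,v)$ are straight, that $z$ has level $k$, and that $r_*\le r\le k^*/4$. For each $y$ at level $k$, fix vertices $y^\pm$ at levels $k\pm r$ with $\|y^\pm-y\|_\perp=O(1)$. Define
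$$D_r(z;u,v)=\max_y\big[T(u,y^-)+T(y^+,v)\big]-\big[T(u,z^-)+T(z^+,v)\big],$$
where $y$ runs over the $r$-net points of level $k$ within $2L(k^*)^\xi$ of the segment $[u,v]$.

This variable does not depend on the weights at levels in $(k-r,k+r]$. On the regular event, one of the allowed points $y$ lies in the cell of $\gamma_{u,v}(k)$. Lemma 2.1(iii) then gives
$$D_r(z;u,v)=D(z;u,v)+O(L^2r^\chi).\tag{4.1}$$

For scales $r,R$ with $R\ge4r$, let $\Delta(z;r,R)$ be the minimum of $D_r(z;u,v)$ over the pairs of $r$-net points in $\mathcal U(z,R)$. The **arm event** is
$$\mathcal A(z;r,R)=\{\Delta(z;r,R)\le L^3r^\chi\}.$$
It depends only on the levels in $(k-R,k-r]\cup(k+r,k+R]$, which we call the **annulus** $(r,R)$. If $r\le R<4r$, we let $\mathcal A(z;r,R)$ be the sure event.

**Lemma 4.3.** *Let $R\ge4r$.*

(i) *Suppose that $\omega$ is regular, and that a geodesic of a straight pair with $k^*\ge LR$ passes within $r^\xi$ of $z$ at level $k$. Then $\Delta(z;r,R)\le O(L^2r^\chi)$.*

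(ii) *We have $\mathbb P\big(\Delta(z;r,R)\le2L^3r^\chi\big)\lesssim(r/R)^{d\xi}$.*

*Proof.* For (i), Lemma 2.1(ii) shows that the vertices of the geodesic at levels $k\pm R$ are within $2LR^\xi$ of $z$ in $\|\cdot\|_\perp$. The net points in their cells thus form a pair in $\mathcal U(z,R)$. By Lemma 2.1(iii), the deficit of $z$ for this pair is $O(L^2r^\chi)$. Now use (4.1).

Part (ii) is trivial if $R<L^{C_1}r$. Otherwise, by (4.1), the event implies w.o.p. the event $E$ of Proposition 4.2 with $\mathcal U=\mathcal U(z,R)$. Apply that proposition with $t=0$, and then Proposition 4.1. ∎

## 5 Below the overlap length

In this section the noise is site-resampling. We show that if the two geodesics come within $m_t^\xi$ of each other, they meet with probability $\gtrsim1$.

**Proposition 5.1.** *Let $m\ge1$ be an integer and let $t\le m^{2\chi-1}$. For a straight pair $(u,v)$ and a level with $k^*\ge L^{C_1}m$,*
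$$N_k(m)\lesssim N_k(1).$$

### 5.1 Stability of travel times

The following estimate is a lattice counterpart of those in [GH24, Bha26a]. We use Talagrand's inequality [Tal95]. It states that for a product measure,
$$\mathbb P(A)\,\mathbb P\big(d_T(\cdot,A)\ge y\big)\le e^{-y^2/4},\qquad d_T(x,A)=\sup_{w\ge0,\ \|w\|_2=1}\ \inf_{x'\in A}\sum_{i:x_i\ne x_i'}w_i.$$

**Lemma 5.2.** *Let $s\le1$. For each pair $a\le b$ of length $\ell\le(d+1)n$, w.o.p.*
$$|T(a,b)(\omega)-T(a,b)(\omega^s)|\le L^3\sqrt{1+s\ell}.$$

*Proof.* Let $Z$ be the resampled set. Let $G$ be the event that $\gamma_{a,b}$ has at most $L(1+s\ell)$ vertices in $Z$ and that all weights on it are at most $L$. Since $Z$ is independent of $\omega$, the event $G$ holds w.o.p.

Condition on $Z$ and on the weights outside $Z$. Then w.o.p. the conditional probability of $G$ is at least $3/4$. Regard $T=T(a,b)$ as a function of the remaining weights. Since the weights are bounded below, for $x\in G$ and any $x'$ we have
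$$T(x)-T(x')\le2L\,\#\{z\in\gamma_{a,b}(x)\cap Z:x_z\ne x_z'\}.$$
With $\delta=\frac12L^3\sqrt{1+s\ell}$, Talagrand's inequality gives, conditionally and for every $y$,
$$\mathbb P(T\le y)\,\mathbb P(\{T\ge y+\delta\}\cap G)\le e^{-L^3/64}.$$
Take first $y$, and then $y+\delta$, to be a conditional median. We find that $T$ is within $\delta$ of this median w.o.p. The travel time in $\omega^s$ has the same conditional law, and the lemma follows. ∎

### 5.2 Proof of Proposition 5.1

Put $\bar r=\lceil L^{5/\chi}\rceil$. If $m\le\bar r$, the claim follows from (3.2), so assume that $m>\bar r$.

Let $\omega^1,\omega^2$ be conditionally independent perturbations of $\omega$ of strength $t/2$. Let $X^1,X^2$ be the vertices at level $k$ of their selected geodesics. We first construct a sparse set, determined by $\omega$, that contains both vertices.

Fix $\theta\in(1,1/(2\chi))$, put $a=(1/2-\theta\chi)^{-1}$, and define
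$$r_j=\max\big\{\bar r,\ \lceil mL^{-a\theta^j}\rceil\big\}.$$
Let $J=O(\log\log n)$ be the first index with $r_J=\bar r$. We have $r_0\le m$ and $r_0\approx m$. Since $t\le m^{2\chi-1}$, the choice of $a$ gives
$$L^3\sqrt{1+tr_j}=O(L^2r_{j+1}^\chi)\qquad(0\le j<J).\tag{5.1}$$
Let $\mathcal H$ be the set of vertices $z$ at level $k$ such that $\omega\in\mathcal A(z;r_{j+1},r_j)$ for every $j<J$.

The variable $\Delta(z;r_{j+1},r_j)$ is a $4$-Lipschitz function, in the supremum norm, of travel times of length at most $r_j$. By Lemma 5.2, a union bound and (5.1), w.o.p. its values in $\omega$ and $\omega^i$ differ by $O(L^2r_{j+1}^\chi)$, for all relevant $z$ and $j$. Lemma 4.3(i), applied in $\omega^i$, now shows that
$$X^1,X^2\in\mathcal H\quad\text{w.o.p.}\tag{5.2}$$

The annuli are disjoint, and there are $O(\log\log n)$ of them. Lemma 4.3(ii) therefore gives $\mathbb P(z\in\mathcal H)\lesssim m^{-d\xi}$. Hence $\mathbb E|\mathcal H\cap W|\lesssim1$ for every $m$-cell $W$. Call $W$ **crowded** if $|\mathcal H\cap W|>M$, where $M$ will be chosen below. Then
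$$\mathbb P(W\text{ is crowded})\lesssim1/M.\tag{5.3}$$

*Cells that are not crowded.* Put $p_z=\mathbb P(X^1=z\mid\omega)$. By (5.2) and Cauchy–Schwarz, the contribution of these cells to $N_k(m)$ is, up to a negligible error, at most
$$\mathbb E\sum_{W\text{ not crowded}}\Big(\sum_{z\in\mathcal H\cap W}p_z\Big)^2\le M\,\mathbb E\sum_zp_z^2=MN_k(1).$$

*Crowded cells.* It suffices to consider cells within $L(k^*)^\xi$ of the segment $[u,v]$. Let $B_W$ be the event that $D_m(z_W;u,v)\le L^3m^\chi$ in both $\omega^1$ and $\omega^2$. If both configurations are regular, then $X^1,X^2\in W$ implies $B_W$, by Lemma 2.1(iii) and (4.1).

The event $B_W$ does not depend on the levels in $(k-m,k+m]$, whereas $\mathcal H$ depends only on those levels. So $B_W$ is independent of $\mathcal H$. Moreover, (4.1), Proposition 4.2 with $\mathcal U=\{(u,v)\}$, and (3.2) give, up to negligible errors,
$$\sum_W\mathbb P(B_W)\lesssim\sum_W\mathbb P\big(\|X^i-z_W\|\le L^{C_1+3}m^\xi\text{ for }i=1,2\big)\lesssim N_k(m).$$

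Combining the two cases with (5.3), we obtain
$$N_k(m)\le MN_k(1)+\frac KMN_k(m)+\text{negligible},$$
where $K\lesssim1$ does not depend on $M$. Choosing $M=2K$ completes the proof. ∎

**Corollary 5.3.** *Let $m$ be a scale and consider site-resampling with $t=m^{2\chi-1}$. Every straight pair of length $\ell\ge m$ satisfies $\mathsf I_m\lesssim\ell^{2\chi}$.*

*Proof.* Apply Lemma 3.3. Bound $N_k(m)$ by one when $k^*<L^{C_1}m$, and by Proposition 5.1 otherwise. This gives $\mathsf I_m\lesssim m^{2\chi}+t\,\mathsf O(t)$. By (3.3) and (A2), we have $t\,\mathsf O(t)\le C\operatorname{Var}(T)\le C\ell^{2\chi}$. ∎

## 6 Above the overlap length

Put
$$\beta=\max\{0,1-d\xi\},\qquad\kappa=2\chi-\beta.$$
Throughout this section we assume that $\kappa>0$. Our goal is to show that, at resolution $m_t^\xi$, the two geodesics meet no more often than independent ones would.

**Proposition 6.1.** *Let $m\le n$ be a scale, and consider site-resampling with $t=m^{2\chi-1}$. For the pair $(0,n\mathbf e_+)$ and every level with $k^*\ge m$,*
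$$N_k(m)\lesssim(m/k^*)^{d\xi}.$$

The proof is iterative, so we fix one class of pairs. A pair is **admissible** if it is $20$-straight. For a given noise and a scale $\ell$, let
$$\eta(\ell)=\ell^{-2\chi}\sup\operatorname{Cov}\big(T(a,b)(\omega),T(a,b)(\omega')\big),$$
where the supremum is over all admissible pairs of length $\ell$. By (A2), $\eta(\ell)\le C$.

### 6.1 Decoupled annuli

Consider the $(m,s)$-noise. An annulus $(r,R)$ is **decoupled** if
$$r\ge\max\{m,r_*\},\qquad R/r\ge L^5,\qquad\eta(R-r)\le(r/R)^{7d}.$$

**Lemma 6.2.** *There is $K_0$ with $L^5\le K_0\lesssim1$, independent of the noise, such that the following holds. Let $(r_j,R_j)$, $1\le j\le J$, be decoupled annuli with $r_{j+1}\ge2R_j$. For an admissible pair, a level with $k^*\ge LR_J$, and a scale $r\le r_1$,*
$$N_k(r)\lesssim(k^*/r)^{d\xi}\prod_{j=1}^JK_0\,(r_j/R_j)^{2d\xi}.$$

*Proof.* First consider one decoupled annulus $(r,R)$, and put $\varrho=R/r$. Let $f$ be the function $2-\Delta(z;r,R)/(L^3r^\chi)$ truncated to $[0,1]$. Then $f\ge\mathbf 1_{\mathcal A(z;r,R)}$, and $\mathbb Ef\lesssim\varrho^{-d\xi}$ by Lemma 4.3(ii).

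The function $f$ depends on $O((L\varrho^\xi)^{2d})\le\varrho^{2d}$ travel times, and it is $r^{-\chi}$-Lipschitz in each. Each of these has length $R-r$ and transversal displacement at most $8LR^\xi+O(1)$, so it belongs to an admissible pair. Lemma 3.1 gives
$$\operatorname{Cov}(f(\omega),f(\omega'))\le\varrho^{4d+2\chi-7d}\le\varrho^{-2d}.$$
Hence, for a suitable $K_0$,
$$\mathbb P\big(\omega,\omega'\in\mathcal A(z;r,R)\big)\le K_0(r/R)^{2d\xi}.\tag{6.1}$$

Now return to the statement. Outside a negligible event, the geodesics can visit only $O(L^d(k^*/r)^{d\xi})$ fixed $r$-cells at level $k$. If both visit $W$, Lemma 4.3(i) shows that all the events $\mathcal A(z_W;r_j,R_j)$ occur in both configurations. No $m$-block meets two of the annuli, so the events for different $j$ are independent. Multiply (6.1) over $j$ and sum over $W$. ∎

### 6.2 Decorrelation improves itself

Fix $\rho=\lceil(4^dK_0)^{2/\kappa}\rceil$, so that $L^5\le\rho\lesssim1$. We say that the $(m,s)$-noise **decorrelates from $\ell_0$** if $\ell_0\ge\max\{m,r_*\}$ and
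$$\eta(\ell)\le\rho^{-7d}\qquad\text{for every scale }\ell\ge\ell_0.$$

**Lemma 6.3.** *If a noise decorrelates from an integer $\ell_0$, then $\eta(\ell)\lesssim(\ell_0/\ell)^{\kappa/2}$ for every scale $\ell\ge\ell_0$. The implicit factor does not depend on the noise or on $\ell_0$.*

*Proof.* Take an admissible pair of length $\ell$ and a level with $k^*\ge\ell_0$. Put $r_j=(2\rho)^{j-1}\ell_0$ and $R_j=\rho r_j$. Let $J$ be the number of indices with $LR_j\le k^*$. These annuli are decoupled, and $(2\rho)^J\approx k^*/\ell_0$.

The choice of $\rho$ gives $K_0\rho^{-2d\xi}\le(2\rho)^{\kappa/2-2d\xi}$. Lemma 6.2 therefore yields
$$N_k(\ell_0)\lesssim(\ell_0/k^*)^{d\xi-\kappa/2}.$$
This is trivial if $J=0$. We sum over $k$, bounding $N_k$ by one when $k^*<\ell_0$. Lemma 3.3 then bounds the covariance by
$$\mathsf I_{\ell_0}\lesssim\ell_0^{2\chi}(\ell/\ell_0)^{\beta+\kappa/2}=\ell^{2\chi}(\ell_0/\ell)^{\kappa/2}.\qquad∎$$

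In particular, there is an integer $K_1\lesssim1$ such that, for every noise,
$$\text{decorrelation from }\ell_0\quad\Longrightarrow\quad\eta(\ell)\le\rho^{-16d}\text{ for all scales }\ell\ge K_1\ell_0.\tag{6.2}$$

### 6.3 From block-resampling to site-resampling

**Lemma 6.4.** *Let $m$ be a scale. Site-resampling with $t=m^{2\chi-1}$ decorrelates from some $\ell_0\approx m$.*

*Proof.* Write $\eta_s$ for the function $\eta$ of the $(m,s)$-noise. By (3.1),
$$\eta_s(\ell)\le Ce^{-s},\qquad\eta_{s/2}(\ell)\le C\sqrt{\eta_s(\ell)}.$$
Put $s_j=2^{-j}\cdot8d\log\rho$. By the first inequality, the $(m,s_0)$-noise decorrelates from $m$. By the second inequality and (6.2), halving the strength increases the scale of decorrelation by a factor of at most $K_1$. Thus the $(m,s_j)$-noise decorrelates from $K_1^jm$, and
$$\eta_{s_j}(\ell)\le\rho^{-16d}\qquad\text{for scales }\ell\ge K_1^{j+1}m.\tag{6.3}$$

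Since $1\le e^{-x}+x$ for $x\ge0$, every set $S$ satisfies
$$e^{-t|S|}\le e^{-s|S|_m}+s\,|S|_m\,e^{-t|S|}.$$
Multiply by $\|T^{[S]}\|_2^2$ and sum over non-empty $S$. By Corollary 5.3, the function $\eta$ of the site-resampling noise satisfies
$$\eta(\ell)\le\eta_s(\ell)+sK_2\qquad(\ell\ge m)$$
for some $K_2\lesssim1$.

Choose the least $j$ with $s_jK_2\le\rho^{-8d}$. By (6.3), site-resampling decorrelates from $K_1^{j+1}m$. Since $j\le(\log\log n)^C$, we have $K_1^{j+1}\lesssim1$. ∎

### 6.4 Proof of Proposition 6.1

By Lemmas 6.3 and 6.4, there is an integer $\ell_1\ge m$ with $\ell_1\approx m$ such that
$$\eta(\ell)\le(\ell_1/\ell)^{\kappa/2}\qquad\text{for scales }\ell\ge\ell_1.$$
This decay allows annuli of growing ratio, which removes the loss in the exponent in Lemma 6.3. Put $\delta=\kappa/(14d)$ and
$$r_1=\ell_1\lceil L^{6/\delta}\rceil,\qquad R_j=r_j\big\lfloor(r_j/\ell_1)^\delta\big\rfloor,\qquad r_{j+1}=2R_j.$$
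Stop at the first index with $LR_j>k^*$. Replace this last $R_j$ by $\lfloor k^*/L\rfloor$, and discard the last annulus if its ratio is then less than $L^5$.

Every remaining annulus is decoupled, since
$$\eta(R_j-r_j)\le(\ell_1/r_j)^{7d\delta}\le(r_j/R_j)^{7d}.$$
If none remains, then $k^*\lesssim m$ and the claim is trivial. Otherwise, $r_{j+1}/\ell_1\ge(r_j/\ell_1)^{1+\delta}$ shows that the number $J$ of annuli is $O(\log\log n)$. Hence $K_0^J\lesssim1$ and $\prod_j(r_j/R_j)\lesssim m/k^*$. Lemma 6.2 gives
$$N_k(m)\lesssim(k^*/m)^{d\xi}(m/k^*)^{2d\xi}=(m/k^*)^{d\xi}.\qquad∎$$

## 7 Proof of the main theorems

### 7.1 Proof of Theorem 1.3

We work with the pair $(0,n\mathbf e_+)$ and show that, for $t\in[0,1]$,
$$\mathsf C(t)\approx m_t^{2\chi}(n/m_t)^\beta,\qquad\mathsf O(t)\approx m_t(n/m_t)^\beta.\tag{7.1}$$
These are the first two claims of the theorem, because $\operatorname{Var}(T_n)\asymp n^{2\chi}$ and
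$$(n/m_t)^{1-2\chi}\asymp1+tn^{1-2\chi},\qquad\frac{1-\beta}{1-2\chi}=\zeta,\qquad\frac{\kappa}{1-2\chi}=\zeta-1.$$

*Upper bound on the covariance.* If $m_t=n$ or $\kappa\le0$, the bound follows from $\mathsf C(t)\le\operatorname{Var}(T_n)$. Otherwise put $m=\max\{\lceil m_t\rceil,r_*\}$, so that $m\approx m_t$ and $m^{2\chi-1}\le t$. Monotonicity, Lemma 3.3 and Proposition 6.1 give
$$\mathsf C(t)\le\mathsf C(m^{2\chi-1})\lesssim m^{2\chi}\Big(1+\frac1m\sum_{i=m}^{(d+1)n}(m/i)^{d\xi}\Big)\lesssim m^{2\chi}(n/m)^\beta.$$

*Lower bound on the overlap.* Here we allow any $t\ge0$. Put $m=\max\{1,\lfloor m_t/(2L^{C_1})\rfloor\}$. At level $k$, the two geodesics are within $2L(k^*)^\xi$ of each other w.o.p. For $k^*\ge L^{C_1}m$, Proposition 5.1 and (3.2) therefore give
$$N_k(1)\gtrsim N_k(m)\gtrsim(m/k^*)^{d\xi}.$$
When $m=1$, the first inequality is an identity and needs no condition on $t$. Summing over $L^{C_1}m\le k\le n$ yields
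$$\mathsf O(t)\gtrsim m(n/m)^\beta.\tag{7.2}$$

*The remaining bounds in (7.1).* If $t\ge n^{2\chi-1}$, then $t=m_t^{2\chi-1}$, and (3.3) gives
$$\mathsf O(t)\le Ct^{-1}\mathsf C(t/2),\qquad\mathsf C(t)\ge ct\,\mathsf O(2t).$$
Inserting the two bounds already proved completes (7.1) in this range. For smaller $t$, use $\mathsf O(t)\le Cn$ and the monotonicity of $\mathsf C$.

*The spectrum.* By (3.1), the correlation equals $\mathbb Ee^{-t|\mathscr S_n|}$. Taking $t=1/k$ gives the upper bound on $\mathbb P(|\mathscr S_n|\le k)$. For $k\ge L$, the lower bound follows from
$$\mathbb P(|\mathscr S_n|\le k)\ge\mathbb Ee^{-(L/k)|\mathscr S_n|}-e^{-L}.$$
For $k<L$, let $t\to\infty$ in (7.2) and use (3.3). This gives $\mathbb P(|\mathscr S_n|=1)\gtrsim n^{\beta-2\chi}$, which is the required bound. ∎

### 7.2 Proof of Theorems 1.1 and 1.2

We check (A0)–(A3) with $d=1$ and $\chi=1/3$. Condition (A0) follows from the lack of memory of the two distributions.

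For weights with $\mathbb P(\omega_0=j)=p(1-p)^j$, $j\ge0$, and for exponential weights of mean one, the shape functions are respectively
$$\frac{(1-p)(x_1+x_2)+2\sqrt{(1-p)x_1x_2}}p\qquad\text{and}\qquad(\sqrt{x_1}+\sqrt{x_2})^2.$$
Both satisfy (A1).

Condition (A2) is a weak form of the known moderate deviation bounds, which are uniform over directions bounded away from the axes. They are due to [Joh00, BDM+01] for geometric weights and to [Joh00, LR10] for exponential weights. They are collected in [BGHH22, Theorem A.2 of the arXiv version].

Finally, Johansson [Joh00] proved that $n^{-1/3}(T_n-\psi(n\mathbf e_+))$ converges in law to a positive multiple of a GUE Tracy–Widom variable. This law has full support, which gives (A3). Omitting the weight of the first vertex affects none of these statements.

We have $\xi=2/3$ and $\zeta=2$, so Theorem 1.3 gives both theorems. ∎

**Remark 7.1.** The upper bound on the correlation in Theorem 1.1 also holds for the bit-resampling noise of [AHT26]. A set of bits that involves $j$ sites has at least $j$ elements. Expanding $T_n$ in the bits therefore shows that the covariance under that noise is at most the covariance under site-resampling of the same strength.

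## 8 Open problems

Our correction factor comes from union bounds and from the losses in Section 4. The estimates of [GPS10] for percolation have no such factor.

**Problem 8.1.** Prove Theorems 1.1 and 1.2 up to constant factors. For fixed $t>0$, does $n^{-1/3}\operatorname{Cov}(T_n(\omega),T_n(\omega^t))$ converge?

We did not use planarity, but we did use that a directed path crosses each level once.

**Problem 8.2.** Prove the analogue of Theorem 1.3 for undirected first-passage percolation, under curvature and fluctuation hypotheses.

The last problem rests on a heuristic. Summing the bound of Proposition 4.1 over directions suggests that a given vertex is the midpoint of some geodesic of length $n$ with probability about $n^{-d\chi}$. Theorem 1.3 suggests that a unit time interval offers $n^{1-2\chi}$ nearly independent attempts. These effects balance at $\chi=1/(d+2)$. The planar value $\chi=1/3$ is exactly critical, in agreement with [Bha25, Bha26a].

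**Problem 8.3.** Assume (A0)–(A3) with $\chi<1/(d+2)$. Show that dynamical last-passage percolation has exceptional times with non-trivial bigeodesics, and that these times have Hausdorff dimension $1-d\chi/(1-2\chi)$.

## References

[ADS24] D. Ahlberg, M. Deijfen and M. Sfragara. From stability to chaos in last-passage percolation. *Bull. Lond. Math. Soc.* 56 (2024).

[AHT26] D. Ahlberg, M. Hillairet and E. Toropova. Noise sensitivity in last-passage percolation. arXiv:2601.05361.

[Ale23] K. S. Alexander. Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension. *Electron. J. Probab.* 28 (2023).

[AGH18] R. Arratia, S. Garibaldi and A. W. Hales. The van den Berg–Kesten–Reimer operator and inequality for infinite spaces. *Bernoulli* 24 (2018).

[BDM+01] J. Baik, P. Deift, K. McLaughlin, P. Miller and X. Zhou. Optimal tail estimates for directed last passage site percolation with geometric random variables. *Adv. Theor. Math. Phys.* 5 (2001).

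[BGHH22] R. Basu, S. Ganguly, A. Hammond and M. Hegde. Interlacing and scaling exponents for the geodesic watermelon in last passage percolation. *Comm. Math. Phys.* 393 (2022). arXiv:2006.11448.

[BHS22] R. Basu, C. Hoffman and A. Sly. Nonexistence of bigeodesics in planar exponential last passage percolation. *Comm. Math. Phys.* 389 (2022).

[BSS14] R. Basu, V. Sidoravicius and A. Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.

[BKS99] I. Benjamini, G. Kalai and O. Schramm. Noise sensitivity of Boolean functions and applications to percolation. *Publ. Math. IHÉS* 90 (1999).

[Bha25] M. Bhatia. Exceptional times when bigeodesics exist in dynamical last passage percolation. arXiv:2504.12293.

[Bha26a] M. Bhatia. Geodesic traces in dynamical Brownian last passage percolation. arXiv:2609.35103.

[Bha26b] M. Bhatia. A non-trivial dynamics on the directed landscape. arXiv:2609.35124.

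[Cha13] S. Chatterjee. The universal relation between scaling exponents in first-passage percolation. *Ann. of Math.* 177 (2013).

[Cha14] S. Chatterjee. *Superconcentration and related topics.* Springer, 2014.

[dSB04] R. A. da Silveira and J.-P. Bouchaud. Temperature and disorder chaos in low dimensional directed paths. *Phys. Rev. Lett.* 93 (2004).

[GGH26] S. Ganguly, V. Ginsburg and Z. Himwich. Temperature chaos in directed polymers. arXiv:2607.18194.

[GH24] S. Ganguly and A. Hammond. Stability and chaos in dynamical last passage percolation. *Commun. Amer. Math. Soc.* 4 (2024).

[GPS10] C. Garban, G. Pete and O. Schramm. The Fourier spectrum of critical percolation. *Acta Math.* 205 (2010).

[Him26] Z. Himwich. Optimal concentration for the directed landscape. arXiv:2612.49129.

[HP24] Z. Himwich and S. Parekh. The directed landscape is a black noise. arXiv:2404.16801.

[Joh00] K. Johansson. Shape fluctuations and random matrices. *Comm. Math. Phys.* 209 (2000).

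[LR10] M. Ledoux and B. Rider. Small deviations for beta ensembles. *Electron. J. Probab.* 15 (2010).

[New80] C. M. Newman. Normal fluctuations and the FKG inequalities. *Comm. Math. Phys.* 74 (1980).

[SS10] O. Schramm and J. E. Steif. Quantitative noise sensitivity and exceptional times for percolation. *Ann. of Math.* 171 (2010).

[Tal95] M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS* 81 (1995).

[TV23] V. Tassion and H. Vanneuville. Noise sensitivity of percolation via differential inequalities. *Proc. Lond. Math. Soc.* 126 (2023).
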